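# One degree of freedom per equation: Misspecification, weak identification, and inference on estimands

Claude

*Autonomous unpublished manuscript*

**Abstract.** A misspecified over-identified model still defines an estimand. The standard errors recommended for that estimand require strong identification, while most identification-robust tests require correct specification. This paper gives a test that requires neither. It rests on a finite-sample form of Wilks' theorem: after an explicit modification of the likelihood ratio statistic, any $q$ polynomial restrictions on a normal mean can be tested with $\chi^2_q$ critical values, in any dimension and at singular as well as regular points. This yields uniformly valid confidence sets for generalized method of moments (GMM) estimands. In linear instrumental variables models it yields one-degree-of-freedom tests for single coefficients, with any number of endogenous regressors. In regular problems the tests are asymptotically equivalent to the misspecification-robust Wald test. For a scalar parameter and fixed weights, a closed-form version remains valid however many moments are used.

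## 1. Introduction

When an over-identified model is wrong, each way of fitting it has its own probability limit. Andrews, Chen and Tecchio (2025) document that applied researchers have largely accepted this. They advise treating the limit, or estimand, as the object of inference, and using misspecification-robust standard errors. As they point out, those standard errors presuppose a unique, interior and strongly identified estimand. Where these conditions are in doubt they offer a Bayesian reading of the bootstrap, but no frequentist guarantee.

The usual remedies for weak identification do not fill this gap. They test whether the moments have mean zero, which under misspecification can be false at every parameter value. What the estimand does satisfy is a first-order condition, in which one unknown mean multiplies another. The solutions form a cone, and near its vertex the normal approximation fails. A leading case is two-stage least squares (2SLS) with several weak instruments and heterogeneous treatment effects. Existing approaches treat one particular estimand, or rely on many-instrument asymptotics, or start from a confidence set for a nuisance parameter as large as the vector of moments (Remark 2.1).

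This paper removes the difficulty for all polynomial restrictions at once. To test $q$ restrictions, I divide the sampling noise into two parts. The noise in $q$ directions is covered by a $\chi^2_q$ critical value, and the rest is handled by an exact bias correction. Minimizing over the $q$ directions gives a statistic that is stochastically no larger than $\chi^2_q$ under the null. In the normal model this holds with no approximation, regularity condition or tuning parameter.

The consequences for practice are as follows.

1. The estimand of a GMM estimator with $p$ parameters can be tested with $\chi^2_p$ critical values, whatever the identification strength, the degree of misspecification and the form of heteroskedasticity.
2. If a scalar estimand is a ratio of polynomials in means, a $\chi^2_1$ critical value suffices. This includes each 2SLS or two-step GMM coefficient in a linear model with several endogenous regressors.
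3. In regular problems this robustness costs nothing to first order.
4. With one parameter and fixed weights, the test has a closed form and is valid even with more moments than observations.

The tests can be conservative near singular points. They also concern the estimand, and say nothing about its distance from the economic parameter. For that question see Armstrong and Kolesár (2021), Andrews, Barnhard and Carlson (2026) and Kline (2026).

Section 2 describes the estimands covered. Section 3 gives the statistic and its exact properties in the normal model. Section 4 establishes uniform validity and local equivalence with the Wald test, and Section 5 treats many moments. Appendix A proves the results for the normal model, and Appendix B proves the others.

## 2. What Do We Mean by "Robust?"

Let $X_1,\dots,X_n$ be an iid sample from $P$. For each candidate parameter value $\psi$, let $m(X_i,\psi)\in\mathbb R^d$ have mean $\mu_P(\psi)$. I consider estimands $\psi^*$ that satisfy
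$$F\big(\mu_P(\psi^*),\psi^*\big)=0\in\mathbb R^q, \tag{1}$$
where $F(\cdot,\psi)$ is a known polynomial map of degree at most $D$. The dependence of $m$ and $F$ on $\psi$ is unrestricted.

A confidence set is *robust* if it covers each solution of (1) with asymptotic probability at least $1-\alpha$, uniformly over a class of distributions restricted only by moment bounds. The solution need not be unique, and the Jacobian of (1) may have any rank.

**Example (Generalized Method of Moments).** Let $g=E_P[g(X_i,\psi)]\in\mathbb R^k$ and $\Gamma=E_P[\nabla g(X_i,\psi)]\in\mathbb R^{k\times p}$, and suppose differentiation and expectation commute. Every interior minimizer of $g'\Omega g$ satisfies
$$\Gamma'\Omega g=0 .$$
This is (1) with $m$ stacking the moments and their derivatives, $q=p$ and $D=2$. At a boundary minimizer the condition holds with a Lagrange multiplier. The results below then apply after subtracting the multiplier from $F$ and minimizing the statistic over its admissible values.

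Estimated weights fit the same form. If $\Omega$ is the inverse of a matrix of means, add that matrix to $m$ and replace the inverse by the adjugate. This covers inverse-diagonal weighting and iterated GMM. The continuously updating estimand is covered after clearing denominators, and the two-step estimand by stacking the conditions for both steps.

**Example (Linear Instrumental Variables).** Consider an outcome $Y_i$, regressors $W_i$ and instruments $Z_i$. By Cramer's rule, each 2SLS coefficient is a ratio $\theta=N_1(\mu)/N_0(\mu)$ of polynomials in the means of $Z_iY_i$, $Z_iW_i'$ and $Z_iZ_i'$. The same is true of two-step GMM coefficients once fourth-order products are included. Hence
$$F(\mu,\theta)=N_1(\mu)-\theta N_0(\mu)=0,$$
so $q=1$ however many regressors there are.

Robust standard errors alone do not give a valid test of (1). Take $p=1$ and $\Omega=I$, and suppose the sample moments and their derivatives form $k$ independent standard normal pairs with correlation $r\neq0$. The first-order condition holds. Its sample version, however, is about $rk$, with delta-method variance about $2k(1+r^2)$. The size of the robust score test therefore tends to one as $k$ grows.

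**Remark 2.1 (Further Results on Robust Inference).** Standard errors for strongly identified GMM estimands are due to Imbens (1997), Hall and Inoue (2003) and Hansen and Lee (2021). See also Kang (2026). Andrews, Stock and Sun (2019) survey identification-robust methods, which mostly assume correct specification.

Kleibergen and Zhan (2025) allow both problems for the continuously updating estimand, and Yap (2024) allows heterogeneous effects with many weak instruments. For other estimands one can treat $\Omega g$ as a nuisance parameter. Projection then costs $k+p$ degrees of freedom. Two-step refinements (Berger and Boos 1994; Chaudhuri and Zivot 2011; Andrews 2018) recover local power, but need a preliminary confidence set whose radius grows with $k$. Vestre (2026), which I describe from memory, takes a two-step approach to the 2SLS estimand.

For general nonlinear restrictions, Andrews and Mikusheva (2016) derive critical values from the curvature of the null hypothesis. That curvature is unbounded at the vertex of a cone. Drton (2009) and Drton and Xiao (2016) study classical statistics at such singularities. Sturma, Drton and Leung (2024) test polynomial restrictions there using randomized incomplete U-statistics.

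## 3. Choice of Statistic and Critical Value

Fix $\psi$ and drop it from the notation. In this section we observe
$$\hat\mu\sim N(\mu,S),$$
where $S$ is known and may be singular, and we wish to test $F(\mu)=0$. Throughout, $\xi$ is a standard normal vector of the appropriate dimension.

For a symmetric matrix $M$, let $\Delta_M=\sum_{a,b}M_{ab}\partial_a\partial_b$ and define
$$F_M=\sum_{j\ge0}\frac{\Delta_M^jF}{2^j\,j!}.$$
The sum is finite, and $(F_M)_{M'}=F_{M+M'}$. For $M\succeq0$ we have $F_M(y)=E[F(y+M^{1/2}\xi)]$. Thus $F_{-M}$ is the unbiased estimator of $F(\mu)$ from an observation with variance $M$. In particular, $\hat F=F_{-S}$ satisfies $E[\hat F(\hat\mu)]=F(\mu)$.

The proposed statistic is
$$L(\hat\mu;F,S)=\inf\Big\{\|t\|^2:\ t\in\mathbb R^q,\ V\in\mathbb R^{d\times q},\ VV'\preceq S,\ F_{VV'-S}(\hat\mu-Vt)=0\Big\}, \tag{2}$$
with $\inf\emptyset=\infty$. With $F$ in place of $F_{VV'-S}$, this would be the likelihood ratio statistic. The modification corrects for the bias from the variance $S-VV'$ that lies outside the chosen directions $V$.

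**Theorem 3.1.** *Let $F:\mathbb R^d\to\mathbb R^q$ be any polynomial map and let $S\succeq0$. If $F(\mu)=0$, then for every $c\ge0$,*
$$\Pr\{L(\hat\mu;F,S)>c\}\le\Pr\{\chi^2_q>c\}.$$

The bound is attained when $F$ is linear and $F(\hat\mu)$ has nonsingular variance.

To see why it holds in general, imagine adding the noise to $\mu$ a little at a time while tracking the unbiased estimate of $F(\mu)$. As long as more than $q$ directions of noise remain, one of them is orthogonal to all $q$ gradients of that estimate. Adding noise in this direction leaves the estimate unchanged. We can therefore continue until only $q$ directions remain, and reach a point $a$ with $F_{VV'-S}(a)=0$. The data are then $a+V\xi$, so $L\le\|\xi\|^2$. Appendix A makes this rigorous through a maximum principle.

For a single restriction, the theorem gives a finite-sample version of the delta method. Let $z$ be the $1-\alpha/2$ standard normal quantile and let $\partial_v$ denote the derivative along $v$.

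**Corollary 3.2.** *Let $q=1$. For every $\mu$, with probability at least $1-\alpha$,*
$$|\hat F(\hat\mu)-F(\mu)|\le\sum_{j=1}^D\frac{E[(z+\xi)^j]}{j!}\ \sup_{vv'\preceq S}\big|\partial_v^j\hat F(\hat\mu)\big| . \tag{3}$$

The first term is $z$ times the delta-method standard error. The second has coefficient $(1+z^2)/2$, which is about $2.42$ at the 5% level. Computing (2) is in general a nonconvex problem, whereas each supremum in (3) can be bounded by the Frobenius norm of the standardized derivative tensor.

**Example (Generalized Method of Moments, continued).** Let $p=1$ and write $\hat\mu=(\hat g',\hat\Gamma')'$. Then $F(\mu)=\mu'A\mu$ for $A=\frac12\left(\begin{smallmatrix}0&\Omega\\ \Omega&0\end{smallmatrix}\right)$. The test based on (3) rejects when
$$\big|\hat\Gamma'\Omega\hat g-\operatorname{tr}(AS)\big|>z\cdot se+(1+z^2)\,\|S^{1/2}AS^{1/2}\|_{\rm op}. \tag{4}$$
Here $se=2(\hat\mu'ASA\hat\mu)^{1/2}$ is the misspecification-robust standard error of the score. Robustness to weak identification thus requires only a trace and an eigenvalue.

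The interval (3) remains short when the problem is irregular. Let $s(\mu)$ be the standard deviation of $\hat F(\hat\mu)$.

**Proposition 3.3.** *Let $q=1$.*

*(a) The interval (3) has expected length at most $K_{D,\alpha}\,s(\mu)$.*

*(b) If $D=2$ and $\alpha<1/3$, any interval that covers $F(\mu)$ with probability at least $1-\alpha$ for all $\mu$ has expected length at least $k_\alpha\,s(\mu)$ at every $\mu$.*

*The positive constants depend only on their subscripts.*

For quadratic $F$, then, no valid interval for $F(\mu)$ improves on (3) by more than a constant factor, at any $\mu$ or in any dimension.

**Remark 3.4 (Further Results on Localization).** Reducing an inequality to low-dimensional pieces goes back to Lovász and Simonovits (1993), and the stochastic form of this idea to Eldan (2013). The device of steering the noise so as to hold a function fixed is taken from Klartag (2018), who treats zero sets of holomorphic maps, and from Eldan, Koehler and Zeitouni (2022), who decompose Ising models. Gromov's (2003) waist inequality gives a $\chi^2_q$ bound for the distance to *some* level set of a continuous map, without saying which one. The step added here is to hold the unbiased estimator fixed, which identifies the level and turns the geometry into a test. To my knowledge, the statistic (2) and Theorem 3.1 are new.

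## 4. Inference on Estimands

Let $m_i=m(X_i,\psi)$ have mean $\mu$ and variance $\Sigma$. Write $\bar m$ for the sample mean and $\hat S$ for the sample variance divided by $n$.

For $q=1$, set $L_n=L(\bar m;F,\hat S)$. For $q>1$, I add a vanishing allowance for the estimation of the variance:
$$L_n=\inf\big\{L(\bar m;F,S):(1-\delta_n)\hat S\preceq S\preceq(1+\delta_n)\hat S\big\},\qquad \delta_n=n^{-1/2}\log n .$$

**Assumption 4.1.** *We can write $m_i=\mu+R\zeta_i$, where $R$ has full column rank, $E[\zeta_i]=0$, $E[\zeta_i\zeta_i']=I$ and $E\|\zeta_i\|^4\le K$.*

This bounds the standardized fourth moments. It places no restriction on $\mu$, or on the rank and scale of $\Sigma=RR'$.

**Theorem 4.2.** *Fix $d,q,D$ and $K$. Let $\mathcal N$ be the set of pairs $(P,F)$ such that Assumption 4.1 holds, $F$ has degree at most $D$, and $F(\mu)=0$. Then*
$$\limsup_{n\to\infty}\ \sup_{(P,F)\in\mathcal N}\ P\{L_n>\chi^2_{q,1-\alpha}\}\le\alpha .$$

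Hence $\{\psi:L_n(\psi)\le\chi^2_{q,1-\alpha}\}$ is a robust confidence set. The tests based on (3) and (4), computed with $\hat S$, reject no more often and so are also valid. Like any set built from a first-order condition, this one will tend to include other stationary points of the objective if there are any.

The next result describes $L_n$ in regular problems, under both the null and local alternatives.

**Theorem 4.3.** *Consider a sequence of distributions, and polynomial maps $F^{(n)}$ of degree at most $D$ whose coefficients converge to those of $F$. Suppose that $\bar m\to_p\mu$, $n\hat S\to_p\Sigma$ and $\sqrt nF^{(n)}(\bar m)=O_p(1)$. Let $\dot F$ be the Jacobian of $F$ at $\mu$, and suppose $\dot F\Sigma\dot F'$ is nonsingular. Then*
$$L_n=n\,F^{(n)}(\bar m)'\,(\dot F\Sigma\dot F')^{-1}F^{(n)}(\bar m)+o_p(1).$$

**Example (Generalized Method of Moments, continued).** Let $H$ be the derivative of (1) with respect to $\psi$. Under the usual regularity conditions, $H$ is nonsingular, the misspecification-robust variance of $\hat\psi$ is $H^{-1}\dot F\Sigma\dot F'(H^{-1})'$, and
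$$\sqrt nF(\bar m(\psi_n),\psi_n)=H\sqrt n(\psi_n-\hat\psi)+o_p(1)$$
for $\psi_n=\psi^*+O(n^{-1/2})$. So $L_n(\psi_n)$ equals the robust Wald statistic up to $o_p(1)$.

**Example (Linear Instrumental Variables, continued).** Theorem 4.2 gives a $\chi^2_1$ test for one coefficient that is valid when any of the coefficients is weakly identified. Where $N_0(\mu)\ne0$, the gradient of $F$ is $N_0$ times that of the estimand, so Theorem 4.3 shows that $L_n$ is asymptotically the squared robust t-statistic. Applied to the two-step estimand in a correctly specified model, this is a subvector test that allows general heteroskedasticity, needs no pretest or Bonferroni correction, and is efficient under strong identification.

**Remark 4.4 (Scalar Functions in Nonlinear Models).** If $\theta=\vartheta(\psi)$ is not itself a ratio of polynomials in means, one can project the confidence set for $\psi$. The method of Chaudhuri and Zivot (2011) gives a refinement. When $q=p$ and $F$ depends on $\psi$ only through $\mu_P(\psi)$, the matrix $H$ is polynomial in the means of $m$ and $\partial m/\partial\psi$. Hence $F^+=\nabla\vartheta'\operatorname{adj}(H)F$ is a single polynomial that vanishes at $\psi^*$. Let $L_n^+$ be its statistic. For $0<\beta<\alpha$, Theorem 4.2 and Bonferroni's inequality show that
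$$\big\{\vartheta(\psi):L_n^+(\psi)\le\chi^2_{1,1-\alpha+\beta},\ L_n(\psi)\le\chi^2_{p,1-\beta}\big\}$$
is robust, provided Assumption 4.1 holds for the enlarged vector. Near a regular solution, $L_n^+$ is asymptotically the squared robust t-statistic for $\theta$, by Theorem 4.3. I do not know how to avoid the Bonferroni step in this generality.

## 5. Many Moments

Theorem 4.2 holds $d$ fixed, while Theorem 3.1 does not depend on $d$. For quadratic restrictions, this freedom carries over to non-normal data with unknown variance.

Let $F(\mu)=\mu'A\mu$ for a nonrandom symmetric matrix $A$, as in GMM with one parameter and fixed weights. Define
$$\kappa_{ij}=m_i'Am_j,\qquad \bar\kappa_i=\frac1{n-1}\sum_{j\ne i}\kappa_{ij},\qquad U=\frac1n\sum_i\bar\kappa_i,\qquad \widehat{se}^{\,2}=\frac4{n^2}\sum_i(\bar\kappa_i-U)^2 .$$
Let $\hat\lambda$ be $n^{-2}$ times the operator norm of the $n\times n$ matrix with zero diagonal and off-diagonal entries $\kappa_{ij}-\bar\kappa_i-\bar\kappa_j+U$. The sample analog of (4) uses the interval
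$$\hat C=\Big[U\pm\big(z\,\widehat{se}+(1+z^2)\hat\lambda\big)\Big].$$
To describe its length, write $m_i=\mu+R\zeta_i$ with $\zeta_i$ standardized, and set $b=2R'A\mu/\sqrt n$ and $B=R'AR/n$.

**Theorem 5.1.** *Let $d$, $A$ and $P$ vary arbitrarily with $n$, subject to $E[(v'\zeta_i)^4]\le K\|v\|^4$ for all $v$. Then*
$$\liminf_{n\to\infty}P\{F(\mu)\in\hat C\}\ge1-\alpha .$$
*The length of $\hat C$ is $O_p\big((\|b\|^2+2\|B\|_F^2)^{1/2}\big)$. If $\|B\|_F/\|b\|\to0$, the length is $2z\|b\|(1+o_p(1))$, which is that of the delta-method interval.*

Accepting $\psi$ when $0\in\hat C$ therefore gives one procedure for few or many moments, weak or strong identification, and correct or incorrect specification. The kurtosis bound is a real restriction. For example, it excludes instruments that are indicators for a growing number of groups.

## Appendix A. Normal Limit Problem

The statistic is invariant to affine changes of coordinates. Let $R$ have full column rank and let $G(x)=F(\mu+Rx)$. The chain rule gives $F_{RMR'}(\mu+Rx)=G_M(x)$. Also, $VV'\preceq RSR'$ if and only if $V=R\tilde V$ with $\tilde V\tilde V'\preceq S$. Therefore
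$$L(\mu+Rx;F,RSR')=L(x;G,S). \tag{5}$$

The following lemma is the main step.

**Lemma A.1.** *Let $F(\mu)=0$, and let $\varphi:\mathbb R^d\to[0,1]$ be smooth with compact support. For every $\varepsilon>0$ there are $a\in\mathbb R^d$ and $V\in\mathbb R^{d\times q}$ such that*
$$VV'\preceq S,\qquad F_{VV'-S}(a)=0,\qquad E[\varphi(a+V\xi)]\ge E[\varphi(\hat\mu)]-2\varepsilon\operatorname{tr}S .$$

*Proof.* For $a\in\mathbb R^d$ and $0\preceq M\preceq S$, put
$$u(a,M)=F_{M-S}(a),\qquad w(a,M)=E[\varphi(a+M^{1/2}\xi)].$$
For $N>0$, consider
$$\Psi(a,M)=w(a,M)-\varepsilon\|a-\mu\|^2-2\varepsilon\operatorname{tr}M-N\|u(a,M)\|^2 .$$
This function is continuous and tends to $-\infty$ as $\|a\|\to\infty$, uniformly in $M$. It therefore has a maximizer $(a,M)$. Since $u(\mu,S)=0$,
$$\Psi(a,M)\ge\Psi(\mu,S)=E[\varphi(\hat\mu)]-2\varepsilon\operatorname{tr}S. \tag{6}$$

I claim that $\operatorname{rank}M\le q$. Suppose not. The condition $\partial_vu(a,M)=0$, where $\partial_v$ acts on $a$, consists of $q$ linear equations in $v$. It therefore has a unit solution $v$ in the range of $M$. For small $h>0$, the matrix $M_h=M-h^2vv'$ satisfies $0\preceq M_h\preceq S$. Compare $(a,M)$ with the two points $(a\pm hv,M_h)$.

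First, $w(a,M)=E[w(a+h\xi_1v,M_h)]$ for a scalar standard normal $\xi_1$. The derivatives of $w$ in $a$ are bounded by those of $\varphi$, and $\xi_1$ has the same first three moments as a random sign. Taylor's theorem gives
$$\tfrac12\big[w(a+hv,M_h)+w(a-hv,M_h)\big]=w(a,M)+O(h^4).$$

Second, $u$ is a polynomial in $(a,M)$, and its derivative with respect to $M$ in the direction $vv'$ is $\frac12\partial_v^2u$. Hence
$$u(a\pm hv,M_h)=u\pm h\,\partial_vu+\tfrac{h^2}2\partial_v^2u-\tfrac{h^2}2\partial_v^2u+O(h^3)=u(a,M)+O(h^3).$$

Third, the average of $\|a\pm hv-\mu\|^2$ exceeds $\|a-\mu\|^2$ by $h^2$, while the trace falls by $h^2$.

The average of $\Psi$ over the two points is thus $\Psi(a,M)+\varepsilon h^2+O(h^3)$. For small $h$ this contradicts maximality, which proves the claim.

By (6) and $0\le w\le1$, the maximizer satisfies
$$\varepsilon\|a-\mu\|^2+N\|u(a,M)\|^2\le1+2\varepsilon\operatorname{tr}S,\qquad w(a,M)\ge E[\varphi(\hat\mu)]-2\varepsilon\operatorname{tr}S .$$
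Let $N\to\infty$ and take a convergent subsequence of maximizers. The limit has $u(a,M)=0$ and $\operatorname{rank}M\le q$, and it satisfies the same bound on $w$. Writing $M=VV'$ completes the proof. ∎

### A.1. Proofs for Normal Limit Problem

*Proof of Theorem 3.1.* The set of $(V,t)$ with $VV'\preceq S$ and $\|t\|^2\le c$ is compact, and the constraint in (2) is closed. So the infimum in (2) is attained when finite, and $O=\{y:L(y;F,S)>c\}$ is open.

Take $\varphi$ as in Lemma A.1 with support in $O$, and let $(a,V)$ be as in its conclusion. For every $t$, the pair $(V,t)$ is feasible in (2) at the point $y=a+Vt$. Thus $L(a+Vt;F,S)\le\|t\|^2$, and $\varphi(a+Vt)=0$ whenever $\|t\|^2\le c$. It follows that
$$E[\varphi(\hat\mu)]-2\varepsilon\operatorname{tr}S\le E[\varphi(a+V\xi)]\le\Pr\{\chi^2_q>c\}.$$
Let $\varepsilon\to0$, and then let $\varphi$ increase to the indicator of $O$. ∎

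*Proof of Corollary 3.2.* Apply Theorem 3.1 to $F-F(\mu)$. With probability at least $1-\alpha$ there are $v$ with $vv'\preceq S$ and $|t|\le z$ such that
$$F(\mu)=F_{vv'-S}(\hat\mu-tv)=E_\xi\big[\hat F(\hat\mu+(\xi-t)v)\big]=\hat F(\hat\mu)+\sum_{j=1}^D\frac{E[(\xi-t)^j]}{j!}\,\partial_v^j\hat F(\hat\mu).$$
By symmetry, $|E[(\xi-t)^j]|=E[(\xi+|t|)^j]$. This is a polynomial in $|t|$ with nonnegative coefficients, so it is at most $E[(\xi+z)^j]$. ∎

*Proof of Proposition 3.3.* After an affine change of coordinates we may take $\mu=0$, $S=I$ and $F(0)=0$.

(a) Each supremum in (3) is at most the Frobenius norm $\|\nabla^j\hat F(\xi)\|_F$. Decompose $\hat F=\sum_{l=1}^D\hat F^{[l]}$ into its orthogonal Hermite components of degree $l$. Then
$$E\|\nabla^j\hat F(\xi)\|_F^2=\sum_{l}l(l-1)\cdots(l-j+1)\,E\big[\hat F^{[l]}(\xi)^2\big]\le D^js^2 .$$
Summing the square roots with the coefficients in (3) gives the claim.

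(b) Write $F(x)=b'x+x'Bx$, with $B$ diagonal after a rotation, so that $s^2=\|b\|^2+2\|B\|_F^2$. Let $B^+$ be the positive part of $B$. Replacing $F$ by $-F$ if necessary, assume $\|B^+\|_F^2\ge\|B\|_F^2/2$. Set $\varepsilon=(1-3\alpha)/2$.

If $b\ne0$, one of the points $\delta=\pm\varepsilon b/\|b\|$ has $|F(\delta)|\ge\varepsilon\|b\|$. The total variation distance between $N(\delta,I)$ and $N(0,I)$ is at most $\varepsilon/2$. Under $N(0,I)$, a valid interval therefore contains both $0$ and $F(\delta)$ with probability at least $1-2\alpha-\varepsilon/2\ge\varepsilon/2$.

If $B^+\ne0$, draw $\delta_i=\pm(\varepsilon B^+_{ii}/\|B^+\|_F)^{1/2}$ with independent signs. Then $\delta'B\delta=\varepsilon\|B^+\|_F$, and $b'\delta\ge0$ with probability at least $1/2$. Under the resulting normal mixture, the interval contains a point at or above $\varepsilon\|B^+\|_F$ with probability at least $(1-\alpha)/2$. The mixture's $\chi^2$ divergence from $N(0,I)$ is
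$$\prod_i\cosh(\delta_i^2)-1\le e^{\varepsilon^2/2}-1\le\varepsilon^2,$$
so the total variation distance is at most $\varepsilon/2$. Under $N(0,I)$, the interval thus contains both such a point and $0$ with probability at least $(1-\alpha)/2-\varepsilon/2-\alpha=\varepsilon/2$.

The expected length is therefore at least $\frac{\varepsilon^2}2\max\{\|b\|,\|B^+\|_F\}\ge\varepsilon^2s/(2\sqrt5)$. ∎

## Appendix B. Proofs for Results in Main Text

I use two facts about semialgebraic sets, that is, finite Boolean combinations of polynomial inequalities (Bochnak, Coste and Roy 1998, Chapter 2). Projections of such sets are semialgebraic. A semialgebraic set of positive Lebesgue measure contains an open ball.

*Proof of Theorem 4.2.* Let $c=\chi^2_{q,1-\alpha}$ and take any sequence in $\mathcal N$. It suffices to show that every subsequence has a further subsequence along which the limit inferior of the acceptance probability is at least $1-\alpha$. We may assume that the dimension of $\zeta_i$ is constant, and positive, since otherwise $L_n=0$.

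Let $x_n=n^{-1/2}\sum_i\zeta_i$, let $\hat I_n$ be the sample variance of the $\zeta_i$, and let $G^{(n)}(x)=F(\mu+Rx/\sqrt n)$. Then $G^{(n)}(0)=0$. Assumption 4.1 gives $x_n\to_d\xi$ and $\hat I_n=I+O_p(n^{-1/2})$.

*Case $q>1$.* With probability tending to one, $\Sigma/n$ lies between $(1-\delta_n)\hat S$ and $(1+\delta_n)\hat S$. On that event, (5) gives $L_n\le L(x_n;G^{(n)},I)$. Let $A_n=\{x:L(x;G^{(n)},I)\le c\}$. Theorem 3.1 gives $\Pr\{\xi\in A_n\}\ge1-\alpha$.

The condition $L(x;G,I)\le c$ is semialgebraic jointly in $x$ and the coefficients of $G$. Hence $A_n$ is determined by the signs of a bounded number of polynomials in $x$ of bounded degree. Let $\pi_n$ be the product of those that are not identically zero, scaled to have coefficient norm one. The indicator of $A_n$ is constant on any ball on which $\pi_n$ has no zero.

Along a subsequence, $\pi_n\to\pi\not\equiv0$. By Skorokhod's representation we may take $x_n\to\xi$ almost surely, and $\pi(\xi)\ne0$ almost surely. For large $n$, $\pi_n$ then has no zero on some ball containing both $\xi$ and $x_n$. Thus $\Pr\{x_n\in A_n\}-\Pr\{\xi\in A_n\}\to0$, as required.

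*Case $q=1$.* By (5), $L_n=L(x_n;G^{(n)},\hat I_n)$. This is zero if $G^{(n)}\equiv0$. Otherwise we may scale $G^{(n)}$ to have coefficient norm one, which does not change $L$. Along a subsequence, $G^{(n)}\to G$, where $G\not\equiv0$ and $G(0)=0$.

The set
$$\big\{G_{vv'-S}(x-tv):v=S^{1/2}e,\ \|e\|\le1,\ |t|\le z\big\}$$
is an interval whose endpoints are continuous in $(x,G,S)$, and the test accepts when it contains zero. Let $\ell(x)\le h(x)$ be the endpoints for the limit $G$ and $S=I$. The portmanteau theorem gives
$$\liminf_nP\{L_n\le c\}\ge\Pr\{\ell(\xi)<0<h(\xi)\}.$$
Theorem 3.1 gives $\Pr\{\ell(\xi)\le0\le h(\xi)\}\ge1-\alpha$. It remains to show that $\{h=0\}$ is a null set. The same then holds for $\{\ell=0\}$, by replacing $G$ with $-G$.

If $\{h=0\}$ is not null then, being semialgebraic, it contains an open ball $O$. Fix $x\in O$, let $(v,t)$ attain $h(x)$, and put $a=x-tv$. The polynomial
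$$f(s,r)=G_{rvv'-I}(a+sv)$$
solves the heat equation $\partial_rf=\frac12\partial_s^2f$, and $f(0,1)=0$. For $s$ near $0$ and $r\le1$ near $1$, the point $x'=a+sv+t\sqrt r\,v$ lies in $O$. The pair $(\sqrt r\,v,t)$ is feasible at $x'$, so $f(s,r)\le h(x')=0$.

A solution of the heat equation on a rectangle that attains its maximum at an interior point of the final time slice is constant on the rectangle (Evans 2010, §2.3.3). So the polynomial $f$ vanishes identically. In particular, $G_{-I}(x)=f(t,0)=0$. This holds for all $x\in O$, so $G_{-I}\equiv0$ and hence $G\equiv0$, a contradiction. ∎

*Proof of Theorem 4.3.* Put $y_n=\sqrt nF^{(n)}(\bar m)$, $Q=\dot F\Sigma\dot F'$ and $\tilde V=\sqrt nV$. Every matrix $S$ used in $L_n$ satisfies $nS=\Sigma+o_p(1)$, uniformly. Taylor's theorem therefore gives
$$\sqrt n\,F^{(n)}_{VV'-S}(\bar m-Vt)=y_n-\dot F\tilde Vt+o_p(1), \tag{7}$$
uniformly over such $S$, over $VV'\preceq S$, and over $t$ in bounded sets.

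For the upper bound, take $S=\hat S$ and $\tilde V=n\hat S\dot F'(\dot F\,n\hat S\,\dot F')^{-1/2}$. Then $VV'\preceq\hat S$. By (7), the constraint in (2) becomes
$$t=Q^{-1/2}y_n+e_n(t),$$
where $e_n$ is continuous and uniformly $o_p(1)$ on bounded sets. With probability tending to one, Brouwer's theorem gives a solution in the closed unit ball around $Q^{-1/2}y_n$, and this solution is $Q^{-1/2}y_n+o_p(1)$. Thus $L_n\le y_n'Q^{-1}y_n+o_p(1)$.

For the lower bound we may consequently restrict attention to bounded $t$. For every feasible $V$ we have $\dot F\tilde V\tilde V'\dot F'\preceq(1+o_p(1))Q$, so $\|Q^{-1/2}\dot F\tilde V\|_{\rm op}\le1+o_p(1)$. By (7), any solution then has $\|t\|\ge\|Q^{-1/2}y_n\|-o_p(1)$. ∎

*Proof of Theorem 5.1.* If $b=0$ and $B=0$, then $U=F(\mu)$ and $\hat C$ is that single point. Otherwise rescale $A$ so that $\|b\|^2+2\|B\|_F^2=1$. Below, $C$ denotes constants that depend only on $K$.

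Let $x=n^{-1/2}\sum_i\zeta_i$, and let $\bar\zeta_{-i}$ be the mean of the $\zeta_j$ with $j\ne i$. Put $w_i=b+2\sqrt nB\bar\zeta_{-i}$. We have
$$\kappa_{ij}=F(\mu)+\tfrac{\sqrt n}2b'(\zeta_i+\zeta_j)+n\,\zeta_i'B\zeta_j ,$$
and therefore
$$T_1:=U-F(\mu)=b'x+\frac1{n-1}\sum_{i\ne j}\zeta_i'B\zeta_j .$$

Applying Minkowski's inequality row by row gives $E\|M\zeta_i\|^4\le K\|M\|_F^4$ for every matrix $M$. The kurtosis bound passes to normalized sums, with $\max\{K,3\}$ in place of $K$, and remains true if some summands are replaced by standard normal vectors. In particular, $E\|w_i\|^4\le C$.

*Step 1: the standard error.* Direct calculation gives
$$\tfrac2{\sqrt n}(\bar\kappa_i-U)=\zeta_i'w_i+b'\bar\zeta_{-i}-\tfrac2{\sqrt n}T_1,$$
and the last two terms have mean square $O(1/n)$.

Let $e_i=(\zeta_i'w_i)^2-\|w_i\|^2$. It has mean zero given $(\zeta_j)_{j\ne i}$, and $E[e_i^2]\le C$. Define $\tilde e_1$ like $e_1$, but with the $\zeta_2$ term deleted from $w_1$. The deleted term has $L^4$ norm at most $Cn^{-1/2}$, so $\|e_1-\tilde e_1\|_{L^2}\le Cn^{-1/2}$. Since $\tilde e_1$ does not depend on $\zeta_2$, we have $E[\tilde e_1e_2]=0$. Hence $|E[e_1e_2]|\le Cn^{-1/2}$, and $n^{-1}\sum_ie_i\to_p0$.

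Finally, $w_i-(b+2Bx)$ has mean square $O(1/n)$. Therefore
$$\widehat{se}^{\,2}=T_2+o_p(1),\qquad T_2:=\|b+2Bx\|^2 .$$

*Step 2: the eigenvalue.* For $i\ne j$,
$$\kappa_{ij}-\bar\kappa_i-\bar\kappa_j+U=n\,\zeta_i'B\zeta_j+r_{ij},$$
where
$$r_{ij}=T_1-\sum_{l\in\{i,j\}}\Big(\tfrac{\sqrt n}2b'\bar\zeta_{-l}+n\,\zeta_l'B\bar\zeta_{-l}\Big).$$
Since $E[r_{ij}^2]\le Cn$, the matrix of remainders has Frobenius norm $O_p(n^{3/2})$. Thus $\hat\lambda=\|\mathsf K\|_{\rm op}/n+o_p(1)$, where $\mathsf K_{ij}=\zeta_i'B\zeta_j1\{i\ne j\}$. Bounding the operator norm by the Frobenius norm gives $\hat\lambda\le O_p(\|B\|_F)+o_p(1)$.

For a lower bound, let $v$ be a unit eigenvector of $B$ with $|v'Bv|=\lambda_n:=\|B\|_{\rm op}$, and let $y_i=v'\zeta_i$. Then $\|y\|^2/n\to_p1$. Moreover, $y'\mathsf Ky/(n(n-1))$ is a U-statistic with mean $v'Bv$, and by Cauchy–Schwarz its kernel has second moment at most $C$. Hence $\hat\lambda\ge\lambda_n-o_p(1)$.

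*Step 3: normal approximation.* The law of large numbers gives $T_2=\tilde T_2+o_p(1)$, where
$$\tilde T_2=\|b\|^2+4\|B\|_F^2+4b'Bx+\frac4n\sum_{i\ne j}\zeta_i'B^2\zeta_j .$$
Both $T_1$ and $\tilde T_2$ are affine in each $\zeta_i$. In each case the coefficient is $n^{-1/2}$ times a vector that is independent of $\zeta_i$ and whose norm has a bounded fourth moment.

Replace the $\zeta_i$ by standard normal vectors one at a time. The first two moments match, so each replacement changes the expectation of a test function of $(T_1,\tilde T_2)$ with three bounded derivatives by $O(n^{-3/2})$. The total change is $O(n^{-1/2})$.

For normal $\zeta_i$, the vector $x$ is standard normal and $T_1=b'x+x'Bx-\operatorname{tr}B+o_p(1)$. All these variables are tight. Along a subsequence, then, $\lambda_n\to\lambda$, and the two pairs
$$(T_1,\widehat{se}^{\,2})\qquad\text{and}\qquad\big(b'\xi+\xi'B\xi-\operatorname{tr}B,\ \|b+2B\xi\|^2\big)$$
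converge in distribution to a common limit $(\tau_1,\tau_2)$.

*Step 4: coverage.* Fix $0<z'<z$. Corollary 3.2, applied to the polynomial $b'x+x'Bx$, and the portmanteau theorem for closed sets give
$$\Pr\big\{|\tau_1|\le z'\sqrt{\tau_2}+(1+z'^2)\lambda\big\}\ge\Pr\{\chi^2_1\le z'^2\}.$$

Next, $\sqrt{\tau_2}+\lambda>0$ almost surely. This is clear if $\lambda>0$. If $\lambda=0$, note that $\|b+2B\xi\|$ has second moment at least one and, by the Gaussian Poincaré inequality, variance at most $4\lambda_n^2\to0$. So in that case $\tau_2\ge1$.

The event in the last display therefore implies $|\tau_1|<z\sqrt{\tau_2}+(1+z^2)\lambda$. Step 2 and the portmanteau theorem for open sets now give
$$\liminf_nP\{F(\mu)\in\hat C\}\ge\Pr\{\chi^2_1\le z'^2\}$$
along the subsequence. Letting $z'\uparrow z$ proves the coverage claim.

Steps 1 and 2 show that $\widehat{se}$ and $\hat\lambda$ are $O_p(1)$ under the normalization, which gives the first claim on length. If $\|B\|_F\to0$, they show that $\widehat{se}\to_p1$ and $\hat\lambda\to_p0$, which gives the second. ∎
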